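\documentclass[11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,mathrsfs,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\CC}{\mathscr C}
\newcommand{\A}{\mathcal A}
\newcommand{\M}{\mathcal M}
\newcommand{\En}{\mathcal E}
\newcommand{\pp}{\mathfrak p}
\DeclareMathOperator*{\osc}{osc}
\newcommand{\step}[1]{\medskip\noindent{\it #1}\par\nopagebreak\noindent}

\begin{document}
\title{Quantitative rigidity of harmonic functions on the supercritical percolation cluster}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We strengthen the three rigidity theorems of Bou-Rabee, Cooperman and Dario for the supercritical percolation cluster of $\Z^d$. The gradient of a nonconstant harmonic function grows at least like an explicit power of the logarithm. An integer-valued harmonic function of growth $\exp(|x|^\gamma)$ with $\gamma<2/3$ is constant. In every dimension, a function with integer-valued Laplacian which decays faster than a dipole has finite support.
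\end{abstract}
\maketitle

\section{Introduction}

\subsection{Overview}
At large scales, harmonic functions on the supercritical percolation cluster behave like harmonic functions on $\R^d$ \cite{BDKY,AD,D,DG}. Bou-Rabee, Cooperman and Dario \cite{BCD} found three properties which nevertheless separate the cluster from the lattice. Almost surely, Lipschitz harmonic functions are constant; integer-valued harmonic functions of linear growth are constant; and, in the plane, a function with integer-valued Laplacian which is $o(|x|^{-1})$ has finite support. They asked whether the second statement holds for faster growth and the third in higher dimensions.

To our knowledge, none of the three statements has been improved since. In this article we improve all of them, in every dimension and throughout the supercritical phase.

\subsection{Main results}
Let $d\ge2$, and let each edge of $\Z^d$ be open independently with probability $\pp\in(\pp_c(d),1)$. Write $\CC$ for the infinite cluster and $E(\CC)$ for its set of open edges. For $u:\CC\to\R$, set
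\[
\Delta u(x):=\sum_{y:\,\{x,y\}\in E(\CC)}(u(y)-u(x)),\qquad \nabla u(e):=u(x)-u(y)\quad\text{for }e=(x,y).
\]
We call $u$ \emph{harmonic} where $\Delta u=0$.

By \cite[Theorem 1.1]{BCD}, the gradient of a nonconstant harmonic function is unbounded. Our first theorem gives a rate, valid at all large scales.

\begin{theorem}\label{t.grad}
Let $0<\kappa<\frac{d-1}{2d-3}$. Almost surely, every nonconstant harmonic function $u:\CC\to\R$ satisfies
\[
\max_{e\in E(\CC),\ e\subset B_R}|\nabla u(e)|\ge(\log R)^\kappa\qquad\text{for all sufficiently large }R.
\]
\end{theorem}

The range is $\kappa<1$ in the plane, and it contains $\kappa=1/2$ in every dimension. A power of $\log R$ is the right scale: for harmonic functions of linear growth, \cite[Theorem 1]{D} and a union bound show that the maximum is $O((\log R)^C)$.

The next theorem replaces the linear growth in \cite[Theorem 1.2]{BCD} by stretched exponential growth. Even the case of quadratic growth was open; see \cite[Section 4.3]{BCD} for a partial result.

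\begin{theorem}\label{t.int}
Let $0<\gamma<2/3$. Almost surely, every harmonic function $u:\CC\to\Z$ with $u(x)=O(\exp(|x|^\gamma))$ is constant.
\end{theorem}

The third theorem extends \cite[Theorem 1.3]{BCD} to all dimensions, which solves \cite[Problem 1.5]{BCD}.

\begin{theorem}\label{t.decay}
Almost surely, every function $u:\CC\to\R$ such that $\Delta u$ is integer-valued and $u(x)=o(|x|^{1-d})$ has finite support.
\end{theorem}

The rate is optimal. Differences of two Green's functions decay like $|x|^{1-d}$ and in general have infinite support. In particular, the planar hypothesis $o(|x|^{-1})$ has to be read as $o(|x|^{1-d})$ when $d\ge3$. In the language of the Abelian sandpile \cite[Section 6]{BCD}, the theorem says that toppling invariants which decay faster than a dipole are local.

Theorem \ref{t.int} relies on the following three-ball inequality. Here and below, maxima over a ball are taken over the vertices of $\CC$ in it.

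\begin{theorem}\label{t.three}
Let $0<\gamma<2/3$. There are $c>0$ and a random variable $\mathcal X$ with a stretched exponential tail such that, for all $R\ge\mathcal X$, all $z\in\R^d$ with $|z|\le R^2$ and all $u:\CC\to\R$ harmonic in $B_{4R}(z)$,
\[
\max_{B_{2R}(z)}|u|\le e^{R^\gamma}\max_{B_R(z)}|u|+e^{-cR^\gamma}\max_{B_{4R}(z)}|u|.
\]
\end{theorem}

Three-ball inequalities with an error term are known on the lattice (see, for example, \cite{FRRS}) and in periodic homogenization \cite{KZ,AKS}. For periodic equations the error is exponentially small, by the large-scale analyticity of \cite{AKS}, which also underlies the recent Liouville theorem \cite{B} for periodic networks. That tool depends on periodicity. Carleman estimates have been transferred from the continuum to periodic equations in \cite{Z} and to discretizations in \cite{LW}. We know of no earlier inequality of this kind on the cluster.

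\subsection{Open questions}
We do not show that the exponents in Theorems \ref{t.grad} and \ref{t.int} are optimal. In particular, \cite[Problem 1.4]{BCD}, which allows arbitrary growth, remains open.

\begin{problem}
For nonconstant harmonic functions of linear growth, is the maximum in Theorem \ref{t.grad} equal to $(\log R)^{(d-1)/(2d-3)+o(1)}$?
\end{problem}

\begin{problem}
Does Theorem \ref{t.three} hold for every $\gamma<1$? The proof below would then give Theorem \ref{t.int} in the same range.
\end{problem}

\subsection{Method and paper outline}
Two ideas come from \cite{BCD}: forcing a current through a few edges by building a wall, and flipping one distant edge to destroy an event. The latter needs a positive density of edges to which the event is sensitive, and this is where planarity enters in \cite{BCD}. Our main observation is that a single path of sensitive edges suffices, if the flipped edge can be located afterwards. Harmonic functions of quadratic growth locate it, because they measure the position of a dipole. We then count configurations by the standard multi-valued map principle. Combining unique continuation with resampling is also familiar from the Anderson--Bernoulli model \cite{BK,DS}. The exponent $2/3$ comes from the factor $\tau^{3/2}$ in the Carleman estimate, as it does in \cite{BK}.

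Section \ref{s.prelim} contains the results we quote and three lemmas. Theorem \ref{t.grad} is proved in Section \ref{s.grad}, and the counting argument is in Section \ref{s.sens}. Theorems \ref{t.int} and \ref{t.three} are proved in Section \ref{s.int}, and Theorem \ref{t.decay} in Section \ref{s.decay}.

\section{Preliminaries}\label{s.prelim}

\subsection{Notation and conventions}
\begin{itemize}[leftmargin=*]
\item $|x|$ is the Euclidean norm, $B_r(z)$ is the closed ball, $B_r:=B_r(0)$, and $\mathbf e_1,\dots,\mathbf e_d$ is the standard basis. The average of $u$ on a finite set $U$ is $(u)_U$.
\item Constants $C,c>0$ depend on $d$, $\pp$ and the exponents which have been fixed.
\item A configuration is denoted by $\omega$. Objects attached to another configuration $\omega'$ carry the same decoration, as in $\CC'$ and $\Delta'$. Opening or closing $e$ gives $\omega+e$ or $\omega-e$. We use $\nabla u(e)$ also for closed edges with both ends in $\CC$.
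\item $\En(u,v):=\sum_{e\in E(\CC)}\nabla u(e)\nabla v(e)$, $\En(u):=\En(u,u)$, and $\|u\|_{z,r}^2:=r^{-d}\sum_{\CC\cap B_r(z)}u^2$.
\item $\A_k$ is the space of harmonic functions on $\CC$ with $\|u\|_{0,R}=O(R^k)$.
\end{itemize}
As in \cite[Lemma 2.1]{BCD}, we work on a set of full probability which is stable under changing finitely many edges. On it the infinite cluster is unique and the results quoted below hold. If a Borel condition on $(\omega,u)$ determines $u$ uniquely, then the set of admissible $\omega$ and the map $\omega\mapsto u$ are Borel, by the Lusin--Souslin theorem. This covers all the measurability questions below.

\subsection{Connectivity and homogenization}
Let $\bar G$ be the homogenized Green's function. It is a constant multiple of the fundamental solution of the Laplacian on $\R^d$.

\begin{prop}\label{p.known}
There are $\delta\in(0,1/2]$, $s>0$ and a stationary family of random variables $\M(z)\ge1$, $z\in\Z^d$, with $\P[\M(z)>t]\le C\exp(-t^s/C)$, such that the following hold for all $r\ge\M(z)$.
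\begin{enumerate}[label=(\alph*),leftmargin=*]
\item The set $\CC\cap B_r(z)$ has at least $cr^d$ vertices, and any two of them are joined by an open path of length at most $Cr$. The open cluster of $z$ is infinite or contained in $B_r(z)$.
\item $\A_0$ consists of the constants. For each $p\in\R^d$ there is a harmonic function $\ell_p=p\cdot x+o(|x|)$, the \emph{corrected plane}, which is unique up to a constant and linear in $p$. Every element of $\A_1$ is a corrected plane plus a constant, and
\[
\osc_{\CC\cap B_r(z)}(\ell_p-p\cdot x)\le C|p|r^{1/2}.
\]
\item For each homogeneous harmonic polynomial $P$ of degree $k\in\{1,2\}$ there is $\phi_{P,z}\in\A_k$, linear in $P$ and independent of $r$, with $\|\phi_{P,z}-P(\cdot-z)\|_{z,r}\le Cr^{k-\delta}\max_{|x|\le1}|P(x)|$. If $P(x)=p\cdot x$, then $\phi_{P,z}-\ell_p$ is constant.
\item If $k\in\{0,1\}$, $R\ge2r$ and $u$ is harmonic in $B_R(z)$, then there is $\psi\in\A_k$ with
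\[
\|u-\psi\|_{z,r}\le C(r/R)^{k+1}\|u\|_{z,R}.
\]
\item If $z\in\CC$, there is $g_z:\CC\to\R$ with $-\Delta g_z=\delta_z$ and $|g_z(y)-\bar G(y-z)|\le C|y-z|^{3/2-d}$ whenever $|y-z|\ge\M(z)$.
\end{enumerate}
\end{prop}

Part (a) follows from \cite{AP,PP} and \cite[Chapter 8]{G} by a union bound. Parts (b)--(d) are \cite[Theorem 2]{AD} together with \cite[Theorem 1]{D}. Part (e) is \cite[Theorem 2]{DG}, after subtracting a constant if $d=2$. We write $\ell:=(\ell_{\mathbf e_1},\dots,\ell_{\mathbf e_d})$, so that $\nabla\ell_p(e)=p\cdot\nabla\ell(e)$.

\subsection{Changing finitely many edges}
\begin{lemma}\label{l.pert}
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item If $\mu:\CC\to\R$ has finite support and sum zero, then there is a bounded function $v$ of finite energy such that $\En(v,\varphi)=\sum\mu\varphi$ for all $\varphi$ of finite energy. If $\mu=\Delta h$ with $h=p\cdot x+o(|x|)$, then $\ell_p=h+v$ up to a constant.
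\item Let $e$ be closed, with both ends in $\CC$. Let $\omega'=\omega+e$ and $\mathcal R:=\sup\{\nabla\varphi(e)^2:\En(\varphi)\le1\}$. Then
\[
\nabla\ell_p'(e)=\frac{\nabla\ell_p(e)}{1+\mathcal R},\qquad \En(\ell_p'-\ell_p)\le\nabla\ell_p(e)^2.
\]
\item If $e\in E(\CC)$ and $\nabla\ell(e)\ne0$, then closing $e$ does not change the vertex set of $\CC$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $v$ is the minimizer of $\frac12\En(v)-\sum\mu v$, which is unique up to a constant. Truncating $v$ at its extreme values on the support of $\mu$ does not increase this functional, so $v$ is bounded. Since $-\Delta v=\mu$, the function $h+v$ is harmonic, and (i) follows from Proposition \ref{p.known}(b).

For (ii), let $e=(x,y)$ and take $\mu=\delta_x-\delta_y$, so that $\En(v)=\nabla v(e)=\mathcal R$. With $a:=\nabla\ell_p(e)/(1+\mathcal R)$, the function $\ell_p-av$ has gradient $a$ on $e$ and is harmonic in $\omega'$. It is therefore $\ell'_p$.

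If (iii) failed, closing $e$ would cut off a finite set. Summing $\Delta\ell=0$ over this set gives $\nabla\ell(e)=0$.
\end{proof}

\subsection{Green's identity and Taylor expansion}
\begin{lemma}\label{l.green}
Let $k\in\{1,2\}$ and let $w,\phi$ be harmonic outside a finite set, with $w=o(|x|^{2-d-k})$ and $\|\phi\|_{0,R}=O(R^k)$. Then $\sum_\CC\phi\,\Delta w=\sum_\CC w\,\Delta\phi$.
\end{lemma}

\begin{proof}
Let $\zeta$ equal $1$ on $B_R$ and $0$ outside $B_{2R}$, with $|\nabla\zeta|\le C/R$. Then
\[
\sum_\CC\zeta\,(\phi\Delta w-w\Delta\phi)=\sum_{e=(x,y)\in E(\CC)}\nabla\zeta(e)\bigl(w(x)\nabla\phi(e)-\phi(x)\nabla w(e)\bigr).
\]
Caccioppoli's inequality holds on every subgraph of $\Z^d$. With the Cauchy--Schwarz inequality, it bounds the right side by $CR^{-2}$ times the product of the $\ell^2$ norms of $w$ and $\phi$ on $\CC\cap(B_{3R}\setminus B_{R/2})$. This is $o(1)$.
\end{proof}

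\begin{lemma}\label{l.taylor}
Set $\beta:=2/(d+6)$. Let $k\in\{1,2\}$, $r\ge\M(z)$, $R\ge\max(r^2,16)$ and $R^{-\delta}\le\varepsilon\le2^{-1/\beta}$. Let $h$ be harmonic in $\CC\cap B_R(z)$, and let $H$ be a harmonic function on the unit ball of $\R^d$ with $|H|\le1$ and
\[
\|h-H((\cdot-z)/R)\|_{z,R}\le\varepsilon.
\]
If $P$ is the term of degree $k$ in the Taylor series of $H$ at $0$, then there is $\psi\in\A_{k-1}$ with
\[
\max_{B_r(z)}|R^kh-\phi_{P,z}-\psi|\le Cr^{k+d/2}\varepsilon^\beta.
\]
\end{lemma}

\begin{proof}
Let $\theta:=\varepsilon^\beta\in[R^{-1/4},1/2]$, so that $\theta R\ge2r$. Replace the terms of degree less than $k$ in the Taylor series of $H((\cdot-z)/R)$ by their corrected versions from Proposition \ref{p.known}(c), and call the result $\psi_0\in\A_{k-1}$. Taylor's theorem gives
\[
\|h-\psi_0-R^{-k}\phi_{P,z}\|_{z,\theta R}\le C(\theta^{k+1}+\theta^{-d/2}\varepsilon+R^{-\delta})\le C\theta^{k+1}.
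\]
Apply Proposition \ref{p.known}(d), with $k-1$ in place of $k$, between the radii $\theta R$ and $r$. This yields $\psi\in\A_{k-1}$ with $\|R^kh-\phi_{P,z}-\psi\|_{z,r}\le Cr^k\theta$. Passing to the maximum costs a factor $r^{d/2}$.
\end{proof}

\section{Growth of the gradient}\label{s.grad}

In this section we prove Theorem \ref{t.grad}. We insulate a tube whose length and cross-section are both of order $n$, and then open two holes in its wall. The voltage between the holes is nearly $n$ and the resistance is nearly constant, so a current of nearly $n$ crosses one edge. Only edges near the wall are changed, and their number determines the exponent.

Fix $\eta\in(0,\frac1{2d})$ and a large integer $m$, and set
\[
n:=m^{d-1},\qquad b:=n^\eta,\qquad Q:=[-2n,2n]^d,\qquad F:=\{\M(x)\le b\text{ for all }x\in[-20n,20n]^d\}.
\]
In this section $\nabla\ell_p:=0$ on the open edges of finite clusters. The letter $K$ denotes an exponent which depends only on $d$ and may increase from line to line.

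\begin{prop}\label{p.tube}
For $m$ large, there is a deterministic set $\mathcal K$ of at most $b^Knm^{d-2}$ edges in $Q$ with the following property. For each $p$ with $p_1=|p|_\infty=1$, every $\omega\in F$ can be modified on $\mathcal K$, measurably, into a configuration $\omega'$ such that
\begin{enumerate}[label=(\roman*)]
\item some edge $e\in E(\CC')$ in $Q$ satisfies $|\nabla\ell_p'(e)|\ge nb^{-K}$;
\item the sum of $|\nabla\ell'_p(e)-\nabla\ell_p(e)|^2$ over the edges $e\in E(\CC')$ disjoint from $Q$ is at most $n^K$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorem \ref{t.grad} assuming Proposition \ref{p.tube}]\leavevmode

\step{Step 1: Reduction to corrected planes.}
Suppose that $u$ is harmonic and that $|\nabla u|\le(\log R_j)^\kappa$ on the edges of $\CC$ in $B_{R_j}$, for a sequence $R_j\to\infty$. Subtract a constant so that $u$ vanishes at some vertex. By Proposition \ref{p.known}(a), $|u|\le CR_j(\log R_j)^\kappa$ on $B_{cR_j}$. Part (d) with $k=1$ then shows that, on each fixed ball, $u$ is a limit of elements of $\A_1$. Since $\A_1$ is finite-dimensional, $u\in\A_1$.

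By scaling and lattice symmetry, it now suffices to prove the theorem simultaneously for all $\ell_p$ with $p_1=|p|_\infty=1$. The constant lost in scaling is absorbed by increasing $\kappa$.

\step{Step 2: Counting modifications.}
Choose $\kappa<\kappa'<\frac{d-1}{2d-3}$, and let $m:=\lceil(\log R)^{\kappa'/(d-1)}\rceil$ and $t:=2(\log R)^\kappa$. Since $nm^{d-2}=n^{(2d-3)/(d-1)}$, we can fix $\eta$ so small that
\[
|\mathcal K|=o(\log R),\qquad nb^{-K}\ge2t\quad\text{for large }R.
\]
Let $Z_p$ be the event that $|\nabla\ell_p|\le t$ on all edges of $\CC$ in $B_R$. Consider the $N\ge c(R/n)^d$ points $z\in5n\Z^d\cap B_{R/2}$. Let $F_z$ be the translate of $F$, and let $I_z$ be the image of $Z_p\cap F_z$ under the modification centered at $z$. Conditioning on the edges outside $z+\mathcal K$ gives
\[
\P[I_z]\ge\min(\pp,1-\pp)^{|\mathcal K|}\,\P[Z_p\cap F_z].
\]

Suppose that $\omega'$ lies in $I_{z_1},\dots,I_{z_j}$ for distinct $z_i$, and let $\omega$ be a preimage for $z_1$. By (i), each box $z_i+Q$ contains an edge with $|\nabla\ell'_p|\ge2t$. For $i\ge2$, this edge is open in $\omega$ and has $|\nabla\ell_p|\le t$. Hence $(j-1)t^2\le n^K$ by (ii), and so $\sum_z\P[I_z]\le n^K$.

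Let $G_R$ be the event that at least half of the $F_z$ occur. We have shown that
\[
\P[Z_p\cap G_R]\le\frac2N\sum_z\P[Z_p\cap F_z]\le R^{-d+o(1)},
\]
uniformly in $p$. By Markov's inequality, $\P[G_R^c]\le2\P[F^c]\le Cn^d\exp(-b^s/C)$, which is summable along $R=2^k$.

\step{Step 3: Conclusion.}
Take an $R^{-1/2}$-net of the slopes with at most $CR^{(d-1)/2}$ points. By the Borel--Cantelli lemma, almost surely, for large $R=2^k$, no $Z_p$ with $p$ in the net occurs. By Proposition \ref{p.known}(b), $|\nabla\ell|\le CR^{1/2}$ in $B_R$ for large $R$. So every slope has an edge in $B_R$ with $|\nabla\ell_p|\ge t-C\ge(\log 2R)^\kappa$.
\end{proof}

The proof of Proposition \ref{p.tube} uses some resistance bounds on the full lattice. In $\Z^d$, define
\[
T_j:=[-n-j,n+j]\times[-m-j,m+j]^{d-1},\qquad T:=T_0,\qquad V:=[-10n,10n]^d\setminus T.
\]
Let $S$ be the set of edges $(x,y)$ with $x\notin T$ and $y\in T$, so that $|S|\le Cnm^{d-2}$. The outer and inner ends of these edges form the sets $\partial T$ and $\partial^-T$. Let $\Sigma_\pm:=\{\pm(n+1)\}\times[-m,m]^{d-1}\subset\partial T$. Write $\mathcal D_U(\varphi)$ for the sum of $|\nabla\varphi|^2$ over all lattice edges in $U$.

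\begin{lemma}\label{l.lattice}
Every function $\varphi$ on $T\cup V$ satisfies
\begin{gather*}
\osc_T\varphi\le C\log n\;\mathcal D_T(\varphi)^{1/2},\qquad \osc_{\partial T}\varphi\le C\log n\;\mathcal D_V(\varphi)^{1/2},\\
|(\varphi)_{\Sigma_+}-(\varphi)_{\Sigma_-}|\le Cm^{1-d/2}\log n\;\mathcal D_V(\varphi)^{1/2}.
\end{gather*}
\end{lemma}

\begin{proof}
Let $U$ be a cube of side $r$, and let $U'\subset U$ be a face or a subset with at least $cr^d$ points. The Poincar\'e inequality, or summation along lines in the case of a face, gives
\[
|(\varphi)_U-(\varphi)_{U'}|\le Cr^{1-d/2}\mathcal D_U(\varphi)^{1/2}.
\]
We add these bounds along chains of cubes.

Each point of $\partial T$ lies in a coordinate half-space disjoint from $T$. There it starts a nested chain of $O(\log n)$ cubes, whose sides at most double at each step and end at $3n$. Any two of the final cubes are linked in $V$ by boundedly many overlapping cubes of side $3n$. This proves the second bound. For the third, start from the cubes of side $2m+1$ in $V$ which have $\Sigma_\pm$ as a face.

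For the first bound, grow the cubes inside $T$ up to side $2m+1$, and then move along the tube in $O(n/m)$ steps with bounded overlap. By the Cauchy--Schwarz inequality, these steps contribute at most $C(n/m)^{1/2}m^{1-d/2}\mathcal D_T(\varphi)^{1/2}=C\mathcal D_T(\varphi)^{1/2}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p.tube}]
We take $m$ so large that constants and $\log n$ are at most $b$.

\step{Step 1: Sealing the tube.}
Define $\pi:\Z^d\to\CC$ as follows. It is the identity on $\CC$, and it sends each finite cluster to a single point of $\CC$ closest to that cluster. On $T\cup V$, Proposition \ref{p.known}(a) gives $|\pi(x)-x|\le2b$. It also shows that the images of two lattice neighbors are joined by an open path of length at most $C_1b$, where we take $C_1\ge3$.

The function $h:=\ell_p\circ\pi$ is harmonic for the open edges of $\omega$ at every point of $\Z^d$. By Proposition \ref{p.known}(b),
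\begin{equation}\label{e.h}
|\nabla h|\le Cb\ \text{ on all lattice edges in }T\cup V,\qquad \osc_{T\cup V}(h-p\cdot x)\le Cn^{1/2}.
\end{equation}

Let $D:=2\lceil10C_1b\rceil$, which is less than $m$. Let $\mathcal K$ be the set of edges with both ends in $T_D\setminus T_{-D}$; it has at most $Cbnm^{d-2}$ elements. Define $\omega^0$ by opening all edges of $\mathcal K\setminus S$ and closing those of $S$.

The layer $T_D\setminus T$ is connected in $\omega^0$. It is joined to infinity, as one sees by following an infinite $\omega$-open path from $T$ after its last visit to $T$. Hence $\CC^0$ contains $(\CC\cup T_D)\setminus T$, is disjoint from $T$, and differs from $\CC$ by a finite set.

\step{Step 2: Comparison with the lattice.}
Set $\pi^0(x):=x$ on $T_{D/2}\setminus T_{-D/2}$ and $\pi^0(x):=\pi(x)$ elsewhere. If $\{x,x'\}\notin S$ is a lattice edge in $T\cup V$, then $\pi^0(x)$ and $\pi^0(x')$ are joined by an $\omega^0$-open path of length at most $Cb$. Indeed, if one end lies in $T_{D/2}\setminus T_{-D/2}$, a shortest lattice path works. Otherwise the path from Step 1 is too short to reach $S$.

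Each open edge is used by at most $Cb^d$ of these paths. So the lattice energy of $\varphi\circ\pi^0$ on either side of $S$ is at most $Cb^{d+1}$ times the $\omega^0$-energy of $\varphi$ on that side. Lemma \ref{l.lattice} gives, for $\varphi:\CC^0\to\R$,
\begin{equation}\label{e.out}
\osc_{\partial T}\varphi\le b^K\En^0(\varphi)^{1/2},\qquad|(\varphi)_{\Sigma_+}-(\varphi)_{\Sigma_-}|\le b^Km^{1-d/2}\En^0(\varphi)^{1/2}.
\end{equation}
Likewise, $\pi^0(T)\supset\partial^-T$ lies in a single $\omega^0$-cluster $U\subset T$. Writing $\En_U$ for the energy on the open edges of $U$,
\begin{equation}\label{e.in}
\osc_{\partial^-T}\varphi\le b^K\En_U(\varphi)^{1/2}.
\end{equation}

\step{Step 3: The voltage along the sealed tube.}
Let $J:=\osc_{\partial T}\ell_p^0$, and let $v:=\ell^0_p-h$ on $\CC^0$. For $(x,y)\in S$, put $j(x,y):=h(x)-h(y)$ if this edge is open in $\omega$, and $j(x,y):=0$ otherwise. Testing the harmonicity of $h$ in $T$ against $1$ and against $h$ gives
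\[
\sum_Sj(x,y)=0,\qquad\sum_Sj(x,y)h(x)\ge\sum_Sj(x,y)h(y)\ge0.
\]
In particular, $\Delta^0h$ has finite support and sum zero on $\CC^0$. Let $\mathcal N$ be the set of newly opened edges outside $T$. By Lemma \ref{l.pert}(i), the last display and \eqref{e.h},
\[
\En^0(v)=\sum_{\CC^0}v\,\Delta^0h=-\sum_{e\in\mathcal N}\nabla h(e)\nabla v(e)+\sum_Sj(x,y)\bigl(\ell^0_p(x)-h(x)\bigr)\le Cb|\mathcal K|^{1/2}\En^0(v)^{1/2}+Cb|S|J.
\]
Therefore
\begin{equation}\label{e.energy}
\En^0(v)\le b^Knm^{d-2}(1+J).
\end{equation}

Since $p_1=1$, \eqref{e.h} gives $(h)_{\Sigma_+}-(h)_{\Sigma_-}\ge n$. The second bound in \eqref{e.out}, applied to $v$, now yields
\[
n-J\le b^K\bigl(n(1+J)\bigr)^{1/2},\qquad\text{hence}\qquad J\ge nb^{-K}.
\]
The first bound in \eqref{e.out} gives $J\le Cn+b^K\En^0(v)^{1/2}$. Together with \eqref{e.energy}, this shows that $J^2+\En^0(v)\le n^K$.

\step{Step 4: Opening two holes.}
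By a fixed rule, choose $e_\pm=(x_\pm,y_\pm)\in S$ with $\ell^0_p(x_+)-\ell^0_p(x_-)=J$. In $\omega^1:=\omega^0+e_-$, the set $U$ is attached to $\CC^0$ by a single edge. So $\ell_p^1$ is $\ell^0_p$ extended to $U$ by the constant $\ell^0_p(x_-)$, and $\nabla\ell^1_p(e_+)=J$. Going from $x_+$ to $y_+$ through $x_-$ and $y_-$, we see from \eqref{e.out} and \eqref{e.in} that $\nabla\varphi(e_+)^2\le b^K\En^1(\varphi)$ for every $\varphi$.

Let $\omega':=\omega^1+e_+$. Lemma \ref{l.pert}(ii) gives $\nabla\ell'_p(e_+)\ge J/(1+b^K)$, which proves (i). It also bounds the sum in (ii) by $2J^2+2\En^0(v)$.
\end{proof}

\section{Sensitivity to a distant edge}\label{s.sens}

Theorems \ref{t.int} and \ref{t.decay} both use the following proposition. It says that a solution which hardly reacts at infinity to distant edges must be trivial.

\begin{prop}\label{p.key}
Fix $r>0$, a finitely supported function $f:\Z^d\to\R$ and an event $E$. For $\omega\in E$, let $u_\omega$ be a solution of $-\Delta u_\omega=f$ on $\CC$, measurable in $\omega$. Assume that
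\begin{equation}\label{e.hyp}
u_{\omega_1}-u_{\omega_2}=o(|x|^{-d})
\end{equation}
whenever $\omega_1,\omega_2\in E$ differ in at most two edges, these edges lie outside $B_r$, and the two infinite clusters have the same vertices. Then, almost surely on $E$, $\nabla u_\omega$ vanishes on all but finitely many edges of $\CC$.
\end{prop}

If the conclusion fails, we find about $R^{1-\eta}$ sensitive edges at distance $R$ and close one of them. The following lemma limits the number of ways to reverse this operation.

\begin{lemma}\label{l.locate}
There is $K=K(d,\pp)$ such that the following holds for all large $b$. For $i=1,2$, let $e_i$ be a lattice edge with both ends in $\CC$, and let $z_i$ be one of its ends. Suppose that $\M(z_i)\le b$ and $|\nabla\ell(e_i)|\ge b^{-d}$. If there is $\lambda\in\R$ such that
\[
\nabla\phi(e_1)=\lambda\nabla\phi(e_2)\qquad\text{for all }\phi\in\A_2,
\]
then $|z_1-z_2|\le b^K$.
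\end{lemma}

\begin{proof}[Proof of Proposition \ref{p.key} assuming Lemma \ref{l.locate}]
Let $\Gamma$ be the subgraph formed by the edges of $\CC$ with $\nabla u_\omega\ne0$. On a finite component of $\Gamma$, we have $\Delta u_\omega<0$ at a maximum point, so the component meets the support of $f$. Thus, if $\Gamma$ is infinite, it has an infinite component and contains an infinite self-avoiding path.

Let $E_R\subset E$ be the event that such a path starts in $B_R$. These events increase with $R$, so it suffices to show that $\P[E_R]\to0$. Set
\[
b:=R^{1/(2Kd+2)},\qquad G_R:=\{\M(x)\le b\text{ for all }x\in B_{3R}\},
\]
and note that $R^d\,\P[G_R^c]\to0$. For an edge $e$ in $B_{3R}\setminus B_{R/2}$, define
\[
A_e:=\{\omega\in E:\ e\in E(\CC),\ \nabla u_\omega(e)\ne0,\ |\nabla\ell(e)|\ge b^{-d}\}.
\]

\step{Step 1: Many edges are sensitive.}
On $E_R\cap G_R$, a portion of the path crosses $B_{2R}\setminus B_R$. Cut it into consecutive pieces, each of which stops when it first reaches distance $b$ from its starting point. There are at least $R/(2b)$ complete pieces, and each has at most $Cb^d$ edges.

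By Proposition \ref{p.known}(b), the vector $\ell$ changes by at least $b-Cb^{1/2}$ along each piece. So each piece contains an edge with $|\nabla\ell(e)|\ge cb^{1-d}\ge b^{-d}$. Therefore
\begin{equation}\label{e.many}
\sum_e\P[A_e]\ge\frac R{2b}\,\P[E_R\cap G_R].
\end{equation}

\step{Step 2: The closed edge can be located.}
Let $\omega\in G_R$. Suppose that $e_1=(x_1,y_1)$ and $e_2=(x_2,y_2)$ are closed in $\omega$ and that $\omega+e_i\in A_{e_i}$. By Lemma \ref{l.pert}(iii), the three infinite clusters have the same vertices. By Lemma \ref{l.pert}(ii), $|\nabla\ell(e_i)|\ge b^{-d}$ also holds in $\omega$.

Write $u_i:=u_{\omega+e_i}$. In the configuration $\omega$,
\[
\Delta u_i=-f+\nabla u_i(e_i)(\delta_{x_i}-\delta_{y_i}).
\]
By \eqref{e.hyp}, Lemma \ref{l.green} applies to $w=u_1-u_2$ with $k=2$. It gives
\[
\nabla u_1(e_1)\nabla\phi(e_1)=\nabla u_2(e_2)\nabla\phi(e_2)\qquad\text{for all }\phi\in\A_2.
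\]
Since $\nabla u_1(e_1)\ne0$, Lemma \ref{l.locate} shows that $|x_1-x_2|\le b^K$. Thus, for $\omega\in G_R$, at most $Cb^{Kd}$ closed edges $e$ satisfy $\omega+e\in A_e$.

\step{Step 3: Conclusion.}
By Step 2,
\[
\sum_e\P[A_e]=\frac{\pp}{1-\pp}\sum_e\P[e\text{ is closed and }\omega+e\in A_e]\le Cb^{Kd}+CR^d\,\P[G_R^c].
\]
Comparing with \eqref{e.many} gives $\P[E_R\cap G_R]\le Cb^{Kd+1}/R=CR^{-1/2}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l.locate}]
Proposition \ref{p.known}(b) gives $|\nabla\ell(e_1)|\le Cb$. Taking for $\phi$ the components of $\ell$, we find $|\lambda|\le Cb^{d+1}$.

Suppose that $R:=|z_1-z_2|>b^K$. Put $a:=(z_1-z_2)/R$ and $\nu:=\nabla\ell(e_1)/|\nabla\ell(e_1)|$. In a plane containing $a$ and $\nu$, take the reflection which maps $a$ to $\nu$, and extend it by zero on the orthogonal complement. This gives a symmetric traceless matrix $M$ of norm one with $Ma=\nu$. Let $P(x):=\frac12x\cdot Mx$ and $\phi:=\phi_{P,z_2}$. By Proposition \ref{p.known}(c) at radius $b$,
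\begin{equation}\label{e.small}
|\nabla\phi(e_1)|=|\lambda\nabla\phi(e_2)|\le Cb^{d+1}b^{2+d/2}.
\end{equation}

The same estimate at radius $2R$ allows us to apply Lemma \ref{l.taylor} at $z_1$, with
\[
k=1,\qquad r=b,\qquad h=\phi/(2R^2),\qquad H=\tfrac12P(\cdot+a),\qquad\varepsilon=CR^{-\delta}.
\]
Since $\nabla H(0)=\nu/2$, we obtain
\[
\bigl|R^{-1}\nabla\phi(e_1)-|\nabla\ell(e_1)|\bigr|\le Cb^{1+d/2}R^{-\delta\beta}.
\]
For $K$ large, this gives $|\nabla\phi(e_1)|\ge\frac12Rb^{-d}$, which contradicts \eqref{e.small}.
\end{proof}

\section{Integer-valued harmonic functions}\label{s.int}

In this section we prove Theorems \ref{t.int} and \ref{t.three}. For an integer-valued function, an error smaller than one is zero. The three-ball inequality therefore becomes an exact unique continuation property, and this verifies the hypothesis of Proposition \ref{p.key}.

\subsection{Ruling out stretched exponential growth}
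\begin{proof}[Proof of Theorem \ref{t.int} assuming Theorem \ref{t.three}]
Fix $\gamma'\in(\gamma,2/3)$, and let $c$ and $\mathcal X$ be given by Theorem \ref{t.three} for $\gamma'$. Fix integers $A\ge1$ and $r\ge10^4$, with $r$ so large that
\begin{equation}\label{e.one}
2A\exp\bigl((54R)^\gamma-cR^{\gamma'}\bigr)<1\qquad\text{for all }R\ge r/100.
\end{equation}
Fix also $g:\Z^d\cap B_r\to\Z$. Call $u:\CC\to\Z$ \emph{admissible} if it is harmonic, agrees with $g$ on $\CC\cap B_r$, and satisfies $|u(x)|\le A\exp(|x|^\gamma)$. Let $E$ be the event that $\mathcal X\le r/100$ and an admissible function exists. There are countably many triples $(A,r,g)$. So it suffices to show that, almost surely on $E$, every admissible function is constant.

\step{Step 1: Unique continuation around two edges.}
Let $\omega_1,\omega_2\in E$ be as in Proposition \ref{p.key}, and let $u_i$ be admissible for $\omega_i$. We claim that $w:=u_1-u_2$ has finite support. It vanishes on $B_r$, and it is harmonic in $\omega_1$ outside the set $Y$ of ends of the differing edges.

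For $x\in\R^d$ with $|x|\ge r/2$, put $\rho(x):=|x|/50$, and call $x$ \emph{null} if $w=0$ on $B_{\rho(x)}(x)$. All points with $|x|=r/2$ are null. Suppose that $x$ is null and that $B_{4\rho(x)}(x)$ misses $Y$. Theorem \ref{t.three} in $\omega_1$, with $R=\rho(x)$, and \eqref{e.one} give $|w|<1$ on $B_{2\rho(x)}(x)$. Hence $w=0$ there, and every $y$ with $|y|\ge r/2$ and $|y-x|\le\rho(x)/2$ is null.

Consider the four half-axes in the directions $\pm\mathbf e_1,\pm\mathbf e_2$. Each edge outside $B_r$ meets the balls $B_{4\rho(x)}(x)$ for at most one of them. So along some half-axis all these balls miss $Y$, and all its points with $|x|\ge r/2$ are null. For $L$ large, the connected set $\{|x|\ge L\}$ meets this half-axis, and all its balls miss $Y$. Its points are therefore null, which proves the claim.

\step{Step 2: Conclusion.}
When $\omega_1=\omega_2$, the claim and the maximum principle show that the admissible function $u_\omega$ is unique. In general the claim gives \eqref{e.hyp}, so Proposition \ref{p.key} applies with $f=0$. Almost surely on $E$, the function $u_\omega$ then takes finitely many values. By the maximum principle it is constant.
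\end{proof}

\subsection{The three-ball inequality}
We smooth $u$ with the Euclidean heat kernel at a mesoscopic scale. The result is almost harmonic in $\R^d$, and a Carleman estimate absorbs the error. We use three known facts. Let $q_s(x,y)$ be the symmetric kernel of $e^{s\Delta}$ on $\CC$.

First, by \cite[Theorem 1]{DG}, there are $\vartheta,\sigma>0$ with the following property. Let $\bar q_s$ be the centered Gaussian density on $\R^d$ with covariance $\sigma^2sI$. For each $\eta>0$ there are random times $\mathcal T(y)$, with a uniform stretched exponential tail, such that for $x,y\in\CC$ and $s\ge\max(\mathcal T(y),|x-y|)$,
\begin{equation}\label{e.lclt}
|q_s(x,y)-\vartheta^{-1}\bar q_s(x-y)|\le Cs^{-(d+1-\eta)/2}\exp\bigl(-|x-y|^2/(Cs)\bigr).
\end{equation}

Second, on every subgraph of $\Z^d$ one has the bound of Davies \cite{Dav},
\begin{equation}\label{e.davies}
q_s(x,y)\le\exp\bigl(-c\min(|x-y|^2/s,\ |x-y|)\bigr).
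\end{equation}

Third, we use H\"ormander's Carleman estimate; see \cite[Section 3]{LL}. There are $\Lambda,\tau_0,C$, depending only on $d$, such that, with $\varphi(x):=e^{-\Lambda|x|}$,
\begin{equation}\label{e.carleman}
\tau^{3/2}\|e^{\tau\varphi}v\|_{L^2(\R^d)}\le C\|e^{\tau\varphi}\Delta_{\R^d}v\|_{L^2(\R^d)}
\end{equation}
for all $\tau\ge\tau_0$ and all $v\in C_c^\infty(\{1/4<|x|<4\})$.

\begin{proof}[Proof of Theorem \ref{t.three}]
Fix $0<\eta<1-3\gamma/2$ and set
\[
\tau:=R^\gamma/2,\qquad\lambda:=R/\tau,\qquad t:=\lambda^2,\qquad b:=R^\eta.
\]
Then $\tau^{1/2}b/\lambda\to0$ as $R\to\infty$, and $\min(\tau^2,R,t)$ exceeds $\tau$ by a positive power of $R$.

Choose $\mathcal X$ larger than a suitable constant and such that, for all $R\ge\mathcal X$, we have $\max(\M(y),\mathcal T(y))\le R^\eta$ for every $y\in B_{2R^2}$. By a union bound, $\mathcal X$ can be taken with a stretched exponential tail. Translate coordinates so that $z=0$, and normalize $\max_{B_{4R}}|u|=1$. Replace $u$ by zero outside $\CC\cap B_{4R}$, and extend it to $\R^d$ as a constant on the unit cube centered at each lattice point.

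\step{Step 1: Smoothing.}
For $x\in\R^d$ and $s\in[t,2t]$, define
\[
U_s(x):=\vartheta^{-1}\sum_{y\in\CC}\bar q_s(x-y)u(y),\qquad u^*(x):=\lambda^{-d}\int_{\R^d}e^{-(\Lambda+1)|x-y|/\lambda}|u(y)|\,dy.
\]
We have $|U_s|+\lambda|\nabla U_s|\le Cu^*$, and $u^*(x')\le Cu^*(x)$ when $|x-x'|\le2\lambda$.

Let $x\in\CC\cap B_{7R/2}$. The function $\Delta u$ is bounded by $4d$ and supported within distance one of the sphere of radius $4R$. So \eqref{e.davies} gives
\[
|e^{s\Delta}u(x)-u(x)|=\Bigl|\int_0^se^{s'\Delta}\Delta u(x)\,ds'\Bigr|\le CtR^de^{-c\min(\tau^2,R)}.
\]
Now compare $e^{s\Delta}u(x)$ with $U_s(x)$. We use \eqref{e.lclt} for $|x-y|\le t$. By \eqref{e.davies}, the terms with $|x-y|>t$ contribute at most $Ce^{-ct}$. Altogether,
\begin{equation}\label{e.close}
|U_s(x)-u(x)|\le C(b/\lambda)u^*(x)+e^{-2\tau}.
\end{equation}

Set $W:=t^{-1}\int_t^{2t}U_s\,ds$. The heat equation gives $\frac12\sigma^2t\,\Delta_{\R^d}W=U_{2t}-U_t$. Every point of $B_{10R/3}$ is within distance $2b$ of $\CC$. Hence \eqref{e.close} and the gradient bound for $U_s$ show that, everywhere in $B_{10R/3}$,
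\begin{equation}\label{e.W}
t|\Delta_{\R^d}W|\le C(b/\lambda)u^*+Ce^{-2\tau},\qquad|u|\le|W|+C(b/\lambda)u^*+e^{-2\tau}.
\end{equation}

\step{Step 2: The Carleman estimate.}
Let $\varpi(x):=\exp(\tau\varphi(x/R))\le e^\tau$ and $I:=\|\varpi u\|$, where all norms are in $L^2(\R^d)$. Since $\varphi$ is $\Lambda$-Lipschitz, $\varpi(x)\le e^{\Lambda|x-y|/\lambda}\varpi(y)$. Young's inequality then gives $\|\varpi u^*\|\le CI$.

Take a smooth cutoff $\zeta$ at scale $R$ which equals one on $\{R/2\le|x|\le3R\}$ and is supported in $\{R/3<|x|<10R/3\}$. Because $|W|+\lambda|\nabla W|\le Cu^*$ and $\lambda/R=1/\tau$,
\[
t|\Delta_{\R^d}(\zeta W)|\le C(b/\lambda+1/\tau)u^*+Ce^{-2\tau}\mathbf 1_{B_{4R}}.
\]
Rescale \eqref{e.carleman} by $R$ and use $R^2=\tau^2t$. We get
\begin{equation}\label{e.absorb}
\|\varpi\zeta W\|\le C\tau^{1/2}\|\varpi\,t\Delta_{\R^d}(\zeta W)\|\le C\bigl(\tau^{1/2}b/\lambda+\tau^{-1/2}\bigr)I+C\tau^{1/2}R^{d/2}e^{-\tau}.
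\end{equation}

\step{Step 3: Conclusion.}
Split $I$ into the contributions of $\{|x|<R/2\}$, of $\{|x|>3R\}$ and of the annulus between them. On the annulus use \eqref{e.W} and \eqref{e.absorb}. The resulting coefficient of $I$ tends to zero, so for large $R$,
\[
I\le CR^{d/2}\Bigl(e^\tau\max_{B_R}|u|+\exp(\tau e^{-3\Lambda})\Bigr).
\]
On the other hand, $I\ge\exp(\tau e^{-5\Lambda/2})\max_{B_{2R}}|u|$. Therefore
\[
\max_{B_{2R}}|u|\le CR^{d/2}\bigl(e^\tau\max_{B_R}|u|+e^{-c\tau}\bigr).
\]
Since $\tau=R^\gamma/2$, the prefactor is absorbed after decreasing $c$.
\end{proof}

\section{Integer-valued Laplacian}\label{s.decay}

In this section we prove Theorem \ref{t.decay}. A function which decays faster than a dipole is asymptotic to a quadrupole. If the quadrupole vanishes, Proposition \ref{p.key} applies. If it does not, a fixed distant edge is sensitive with probability bounded below, and the argument of \cite[Section 5.3]{BCD} gives a contradiction.

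Fix a finitely supported $f:\Z^d\to\Z$. Let $E$ be the event that there is a function $u=o(|x|^{1-d})$ with $-\Delta u=f$ on $\CC$. By the maximum principle, $u$ is unique.

\begin{lemma}\label{l.quad}
Almost surely on $E$, there is a harmonic function $\bar u$ on $\R^d\setminus\{0\}$, homogeneous of degree $-d$, such that $u=\bar u+o(|x|^{-d})$ on $\CC$.
\end{lemma}

\begin{prop}\label{p.quad}
Almost surely on $E$, we have $\bar u\equiv0$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{t.decay} assuming Lemma \ref{l.quad} and Proposition \ref{p.quad}]
If $u$ tends to zero and $\Delta u$ is integer-valued, then $\Delta u$ has finite support. There are countably many such functions $f=-\Delta u$, so we may fix one. After removing a null set from $E$, we have $u=o(|x|^{-d})$ on $E$, and so \eqref{e.hyp} holds. By Proposition \ref{p.key}, almost surely $u$ takes finitely many values. Since it tends to zero, it has finite support.
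\end{proof}

\begin{proof}[Proof of Lemma \ref{l.quad}]
Apply Lemma \ref{l.green} with $k=1$ and $w=u$, first to $\phi\in\A_1$ and then to $\phi=g_x$. This gives
\begin{equation}\label{e.rep}
\sum_\CC f\psi=0\quad\text{for all }\psi\in\A_1,\qquad u(x)=\sum_\CC fg_x.
\end{equation}

Fix $r\ge\M(0)$ such that $B_r$ contains the support of $f$, and put $R:=|x|/2$. By the Borel--Cantelli lemma, $\M(x)\le R$ for all large $x$. The function $g_x$ is harmonic in $B_R$. By Proposition \ref{p.known}(e), up to an additive constant,
\[
R^{d-2}g_x(y)=\bar G\bigl((y-x)/R\bigr)+O(R^{-1/2})\qquad\text{for }y\in\CC\cap B_R.
\]
We apply Lemma \ref{l.taylor} with $k=2$ and $z=0$, after dividing by a constant. It provides $\psi\in\A_1$ such that, on $B_r$,
\[
g_x=\phi_{P_x,0}+\psi+o(R^{-d}),\qquad\text{where }P_x(y):=\tfrac12\,y\cdot\nabla^2\bar G(x)y.
\]
Here we used that $\nabla^2\bar G$ is even and homogeneous of degree $-d$. By \eqref{e.rep}, the lemma holds with $\bar u(x):=\sum_\CC f\phi_{P_x,0}$. This is a linear combination of the entries of $\nabla^2\bar G(x)$, with coefficients independent of $x$.
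\end{proof}

\begin{proof}[Proof of Proposition \ref{p.quad}]
Suppose that $\bar u\not\equiv0$ with positive probability. By homogeneity, there is a deterministic $a\in\Z^d\setminus\{0\}$ such that the event $E_1:=E\cap\{\bar u(a)\ne0\}$ has positive probability. On $E_1$, Euler's identity shows that $\xi:=\nabla\bar u(a)$ is nonzero. Let $\xi_0\ne0$ be a point in the support of the law of $\xi$ on $E_1$.

\step{Step 1: Sensitive edges cannot be closed.}
Let $\omega\in E$, and let $e=(x,y)\in E(\CC)$ satisfy $\nabla u(e)\ne0$ and $\nabla\ell(e)\ne0$. We claim that $\omega-e\notin E$.

Otherwise, let $u'$ be the solution in $\omega-e$. By Lemma \ref{l.pert}(iii), it is defined on the same vertices as $u$. In the configuration $\omega$,
\[
\Delta(u-u')=\nabla u'(e)(\delta_x-\delta_y).
\]
Lemma \ref{l.green} with $k=1$ gives $\nabla u'(e)\nabla\ell(e)=0$, so $\nabla u'(e)=0$. Then $u-u'$ is harmonic and tends to zero. Thus $u=u'$ and $\nabla u(e)=0$, a contradiction.

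\step{Step 2: A distant edge is sensitive with probability bounded below.}
The corrected plane $\ell_{\xi_0}$ is almost surely nonconstant. By stationarity, there are a direction $i$ and $c_0>0$ such that, with $e_j:=(ja,ja+\mathbf e_i)$, the events
\[
F_j:=\{e_j\in E(\CC),\ |\nabla\ell_{\xi_0}(e_j)|\ge2c_0,\ |\nabla\ell(e_j)|\le1/c_0\}
\]
have the same positive probability. The event $E_2:=E_1\cap\{|\xi-\xi_0|\le c_0^2\}$ also has positive probability. On $E_2\cap F_j$ we have $|\nabla\ell_\xi(e_j)|\ge c_0$. Since the product measure is mixing, $\P[E_2\cap F_j]\to\P[E_2]\,\P[F_0]>0$.

On $E_2$, apply Lemma \ref{l.taylor} with $k=1$, $z=ja$, $R=j|a|/2$ and $r=\M(ja)$ to
\[
h:=j^du/A,\qquad H(\zeta):=\bar u(a+|a|\zeta/2)/A,\qquad A:=\max_{|y-a|\le|a|/2}|\bar u(y)|.
\]
By Lemma \ref{l.quad}, we can take $\varepsilon=\varepsilon_j\to0$ almost surely, and the law of $r$ does not depend on $j$. It follows that
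\[
\mathbf 1_{E_2\cap F_j}\bigl(j^{d+1}\nabla u(e_j)-\nabla\ell_\xi(e_j)\bigr)\longrightarrow0\qquad\text{in probability}.
\]
So $\nabla u(e_j)$ and $\nabla\ell(e_j)$ are both nonzero on $E_2\cap F_j$, outside an event of vanishing probability. By Step 1,
\begin{equation}\label{e.piv}
\liminf_{j\to\infty}\P[\omega\in E,\ e_j\text{ is open},\ \omega-e_j\notin E]>0.
\end{equation}

\step{Step 3: Conclusion.}
Let $E_0$ be an event which depends on finitely many edges. For large $j$ it does not depend on $e_j$. The probability in \eqref{e.piv} is then at most $\bigl(1+\frac{\pp}{1-\pp}\bigr)\P[E\triangle E_0]$. A suitable choice of $E_0$ makes this arbitrarily small, which contradicts \eqref{e.piv}.
\end{proof}

\begin{thebibliography}{BDKY}
\bibitem[AP]{AP} P. Antal and A. Pisztora, On the chemical distance for supercritical Bernoulli percolation, \emph{Ann. Probab.} 24 (1996).
\bibitem[AD]{AD} S. Armstrong and P. Dario, Elliptic regularity and quantitative homogenization on percolation clusters, \emph{Comm. Pure Appl. Math.} 71 (2018); arXiv:1609.09431.
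\bibitem[AKS]{AKS} S. Armstrong, T. Kuusi and C. Smart, Large-scale analyticity and unique continuation for periodic elliptic equations, \emph{Comm. Pure Appl. Math.} 76 (2023).
\bibitem[BDKY]{BDKY} I. Benjamini, H. Duminil-Copin, G. Kozma and A. Yadin, Disorder, entropy and harmonic functions, \emph{Ann. Probab.} 43 (2015).
\bibitem[B]{B} A. Bou-Rabee, Stationary harmonic functions on lattices are constant, arXiv:2611.39828.
\bibitem[BCD]{BCD} A. Bou-Rabee, W. Cooperman and P. Dario, Rigidity of harmonic functions on the supercritical percolation cluster, arXiv:2303.04736.
\bibitem[BK]{BK} J. Bourgain and C. Kenig, On localization in the continuous Anderson--Bernoulli model in higher dimension, \emph{Invent. Math.} 161 (2005).
\bibitem[D]{D} P. Dario, Optimal corrector estimates on percolation clusters, \emph{Ann. Appl. Probab.} 31 (2021); arXiv:1805.00902.
\bibitem[DG]{DG} P. Dario and C. Gu, Quantitative homogenization of the parabolic and elliptic Green's functions on percolation clusters, \emph{Ann. Probab.} 49 (2021); arXiv:1909.10439.
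\bibitem[Dav]{Dav} E. B. Davies, Large deviations for heat kernels on graphs, \emph{J. London Math. Soc.} 47 (1993).
\bibitem[DS]{DS} J. Ding and C. Smart, Localization near the edge for the Anderson Bernoulli model on the two dimensional lattice, \emph{Invent. Math.} 219 (2020).
\bibitem[FRRS]{FRRS} A. Fern\'andez-Bertolin, L. Roncal, A. R\"uland and D. Stan, Discrete Carleman estimates and three balls inequalities, arXiv:2003.00491.
\bibitem[G]{G} G. Grimmett, \emph{Percolation}, second edition, Springer, 1999.
\bibitem[KZ]{KZ} C. Kenig and J. Zhu, Propagation of smallness in elliptic periodic homogenization, arXiv:1912.06720.
\bibitem[LL]{LL} J. Le Rousseau and G. Lebeau, On Carleman estimates for elliptic and parabolic operators. Applications to unique continuation and control of parabolic equations, \emph{ESAIM Control Optim. Calc. Var.} 18 (2012).
\bibitem[LW]{LW} Q. L\"u and Y. Wang, A transfer principle for elliptic Carleman estimates: application to discrete Calder\'on stability, arXiv:2610.39750.
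\bibitem[PP]{PP} M. Penrose and A. Pisztora, Large deviations for discrete and continuous percolation, \emph{Adv. Appl. Probab.} 28 (1996).
\bibitem[Z]{Z} Y. Zhang, A Carleman-type inequality in elliptic periodic homogenization, arXiv:2102.06891.
\end{thebibliography}
\end{document}
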